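\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\psc}{\psi^{\mathrm{sc}}_N}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Imag}{Im}

\title{The $\hbar^{-1/3}$ Breakdown Law for Semiclassical Propagation\\ in Randomly Kicked Hamiltonian Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The time of validity of the Van Vleck--Gutzwiller approximation is determined for a kicked particle with one degree of freedom whose kicks contain a smooth Gaussian component of arbitrarily small fixed strength. The classical dynamics is chaotic and forms caustics. We prove that after $N\sim\tau\hbar^{-1/3}$ kicks the mean-square error of the unmodified sum over classical trajectories converges to $e^{\kappa\tau}-1$ as $\hbar\to0$, where $\kappa>0$ is an explicit average over the classical motion. The approximation therefore holds far beyond the Ehrenfest time and fails exactly on the time scale $\hbar^{-1/3}$. This establishes, for random kicks, the law predicted by Sep\'ulveda, Tomsovic and Heller in 1992. The proof is based on the stochastic discrete action that generates the classical map, whose Hessian is treated as a random Jacobi matrix.
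\end{abstract}

\section{Introduction}
\label{sec:intro}

Semiclassical methods represent a solution of the Schr\"odinger equation as a sum over classical trajectories (see \cite{VanVleck}, \cite{Gutzwiller}, \cite{Maslov}). Their accuracy at a fixed time is well understood. How long they stay accurate when the classical motion is chaotic is a long-standing question. We study it for kicked systems of the form
\begin{equation}
\label{eq:map}
p_{n+1}=p_n-V_n'(q_n),\qquad q_{n+1}=q_n+p_{n+1},\qquad V_n=U+\xi_n,
\end{equation}
where $U$ is a periodic potential and the $\xi_n$ are independent smooth random potentials. The corresponding quantum evolution in $L^2(\R)$ is
\begin{equation}
\label{eq:quantum}
\psi_{n+1}=e^{i\hbar\partial_x^2/2}\big(e^{-iV_n/\hbar}\psi_n\big),\qquad \psi_0(x)=a(x)e^{ip_0x/\hbar}.
\end{equation}
When $U$ is a multiple of $\cos x$, the system \eqref{eq:map} is the standard map with Hamiltonian noise. When $U=0$, equation \eqref{eq:quantum} describes a paraxial wave passing through a sequence of random phase screens, and the semiclassical sum is ray theory. The range of validity of ray theory in random media is a practical concern, for example in ocean acoustics (see \cite{Brown}, \cite{Hegewisch}).

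In a chaotic system the number of contributing trajectories grows exponentially, and so does the number of caustics, at which the terms of the sum diverge. For this reason the approximation was first expected to fail at the Ehrenfest time, which is of order $\log(1/\hbar)$ (see \cite{BermanZaslavsky}, \cite{BBTV}). Tomsovic \& Heller \cite{TH91}, \cite{TH93} found numerically that it lasts much longer. Sep\'ulveda, Tomsovic \& Heller \cite{STH} then argued that in a smooth chaotic system the caustics destroy it at a time proportional to $\hbar^{-1/3}$, and they illustrated this with the kicked rotor (see also \cite{TH03}). Their argument is heuristic. The same is true of Kaplan's analysis of the incoherent accumulation of semiclassical errors \cite{Kaplan98}, \cite{Kaplan04}.

Most rigorous results concern logarithmic times. Observables and coherent states are controlled up to the Ehrenfest scale in \cite{CombescureRobert}, \cite{HagedornJoye}, and \cite{BouzouinaRobert}. For uniformly hyperbolic dynamics, Lagrangian states can be followed for any fixed multiple of $\log(1/\hbar)$ (see \cite{Anantharaman}, \cite{NonnenmacherZworski}, and the recent survey \cite{Nonnenmacher}). Ingremeau \& Vogel \cite{IngremeauVogel} used a small random potential to decorrelate the phases of different trajectories in negative curvature, for times $o(\log(1/\hbar))$. An algebraic time, namely $\hbar^{-1/2}$, was reached by Schubert \cite{Schubert} for states associated with unstable manifolds on hyperbolic surfaces. In that setting no caustics form. We know of no earlier proof of accuracy at algebraic times for a chaotic system with caustics, and of no proof of breakdown at the predicted time.

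In this paper we prove both statements for \eqref{eq:quantum} and compute the error throughout the transition. If $\psc$ denotes the Van Vleck--Gutzwiller sum, with no cutoff and no regularization at caustics, then
\begin{equation}
\label{eq:law}
\E\|\psi_N-\psc\|_{L^2}^2\longrightarrow e^{\kappa\tau}-1\qquad\text{as }\hbar\to0,\quad N\hbar^{1/3}\to\tau,
\end{equation}
with an explicit constant $\kappa\in(0,\infty)$. The noise may be arbitrarily weak, but it is held fixed as $\hbar\to0$. The noiseless rotor is not covered.

We view trajectories as critical points of a stochastic discrete action. Two trajectories interfere coherently only if their actions differ by $O(\hbar)$, and this forces them to stay within a distance $O(\hbar^{1/3})$ of each other. Their difference is then a null vector of a random Jacobi matrix, so it is exponentially localized near a few instants. Each of these instants contributes a factor $\kappa\hbar^{1/3}$, and summing over their positions gives \eqref{eq:law}. Several tools are taken from the theory of random Schr\"odinger operators: the integral operators of Kunz \& Souillard \cite{KunzSouillard}, the fractional moments of Aizenman \& Molchanov \cite{AizenmanMolchanov}, and complex shifts of the disorder, as in \cite{CFS}.

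\paragraph{Main content}
The argument is divided as follows.
\begin{description}
\item In Section~\ref{sec:action} we define the discrete action and the semiclassical wave function, estimate the inverse of the Hessian, and define $\kappa$.
\item In Section~\ref{sec:overlap} we show that the mean overlap of $\psc$ with $\psi_N$ is $1+O(N\hbar^{1/2})$.
\item In Section~\ref{sec:norm} we compute the mean-square norm of $\psc$ by counting pairs of trajectories.
\item In Section~\ref{sec:breakdown} we deduce the main result, Theorem~\ref{thm:main}.
\item Section~\ref{sec:summary} collects the conclusions and the questions that remain open.
\end{description}

\section{Stochastic discrete action}
\label{sec:action}

\subsection{The semiclassical wave function}
\label{sec:setting}

The following assumptions are in force in the whole paper.
\begin{itemize}
\item[(H1)] The potential $U$ is real, smooth and $2\pi$-periodic, $p_0\in\R$, and $a$ is a real smooth function supported in a compact interval $K$, with $\int a^2=1$.
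\item[(H2)] The $\xi_n$ are independent copies of a centered stationary Gaussian process $\xi$ with $\E\,\xi(x)\xi(0)=\int\cos(\omega x)\Phi(\omega)\,d\omega$. The function $\Phi\ge0$ is even, and $\sigma_j^2=\int\omega^{2j}\Phi(\omega)\,d\omega\in(0,\infty)$ for all $j\ge0$.
\end{itemize}
The constants $C,c>0$ may depend on $U$, $a$, $\Phi$, but not on $N$ or $\hbar$, and $\hbar$ is always sufficiently small. We write $\gamma_j$ for the centered normal density with variance $\sigma_j^2$.

We use three standard consequences of (H2). First, $\xi$ is smooth and $\sup_x|\xi^{(j)}(x)|/(1+|x|)$ has all moments, so $\psi_N$ is a Schwartz function whose seminorms have all moments. Second, the even and odd parts of $\xi$ about any point are independent. Third, any finite family of distinct variables $\xi^{(j)}(x)$ is nondegenerate, since a nonzero exponential polynomial cannot vanish on $\{\Phi>0\}$. By the Riemann--Lebesgue lemma, the nondegeneracy of the joint law of the $2$-jets at $x$ and $x'$ is uniform on $|x-x'|\ge\delta$, for each $\delta>0$.

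For a sequence $q=(q_0,\dots,q_N)$ define the discrete action
\begin{equation}
\label{eq:action}
S(q)=p_0q_0+\sum_{n=0}^{N-1}\Big[\tfrac12(q_{n+1}-q_n)^2-V_n(q_n)\Big].
\end{equation}
With the convention $q_{-1}=q_0-p_0$, we have $\partial S/\partial q_n=2q_n-q_{n-1}-q_{n+1}-V_n'(q_n)$ for $0\le n<N$. Hence the critical points of $S$ at fixed $q_N$ are the trajectories of \eqref{eq:map} with initial momentum $p_0$. The Hessian in the variables $q_0,\dots,q_{N-1}$ is
\begin{equation}
H=L-\diag\big(V_n''(q_n)\big),
\end{equation}
where $L$ is the tridiagonal matrix with diagonal $(1,2,\dots,2)$ and off-diagonal entries $-1$. The leading minors of $H$ solve the linearization of \eqref{eq:map}, so $\det H=\partial q_N/\partial q_0$.

For a complex symmetric $n\times n$ matrix $X$ with $\Imag X\ge0$, let $\Delta(X)$ be the product of the principal square roots of its eigenvalues. This function is continuous, $\Delta(X)^2=\det X$, and for $\Imag X>0$ it is holomorphic and satisfies
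\begin{equation}
\label{eq:Fresnel}
(2\pi i\hbar)^{-n/2}\int_{\R^n}e^{i\langle z,Xz\rangle/2\hbar}\,dz=\Delta(X)^{-1}.
\end{equation}
For a real matrix with Morse index $\mu$ we have $\Delta(X)=|\det X|^{1/2}e^{i\pi\mu/2}$. The \emph{Van Vleck--Gutzwiller sum} is
\begin{equation}
\label{eq:VV}
\psc(x)=\sum_{q:\ q_N=x}a(q_0)\,\Delta(H)^{-1}e^{iS(q)/\hbar},
\end{equation}
where $q$ runs over the trajectories with $q_0\in K$. By Sard's theorem, for almost every $x$ this is a finite sum of finite terms. The area formula turns $\int dx\sum_{q_N=x}$ into $\int|\det H|\,dq_0$.

Consider the trajectory with a fixed starting point $q_0$. Since $q_n$ depends only on $\xi_0,\dots,\xi_{n-1}$, the processes $\xi_n(q_n+\cdot)$ are again independent copies of $\xi$. We write
\begin{equation}
\label{eq:jets}
\xi_n'(q_n)=f_n,\qquad \xi_n''(q_n)=g_n,\qquad V_n'''(q_n)=t_n+\varsigma\zeta_n,\qquad t_n=U'''(q_n)-\frac{\sigma_2^2}{\sigma_1^2}f_n,
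\end{equation}
where $\varsigma^2=\sigma_3^2-\sigma_2^4/\sigma_1^2>0$. All the variables $f_n$, $g_n$, $\zeta_n$ are independent centered Gaussians, with variances $\sigma_1^2$, $\sigma_2^2$, $1$, respectively. The trajectory is determined by the $f_n$ alone:
\begin{equation}
\label{eq:chain}
q_{n+1}=2q_n-q_{n-1}-U'(q_n)-f_n.
\end{equation}
Thus, conditionally on the trajectory, $H$ is a Jacobi matrix with independent Gaussian diagonal entries. In particular, $\det H\neq0$ almost surely.

\subsection{The inverse of the Hessian}

We denote by $M_E$ the principal submatrix of $M$ with index set $E$. An empty determinant equals $1$.

\begin{lem}[{\bf Fractional moments}]
\label{lem:Green}
Let $M$ be a tridiagonal matrix indexed by $I=\{1,\dots,b\}$, with off-diagonal entries $-1$ and diagonal entries $u_n-g_n+i\rho$. Here $u_n\in\R$ and $\rho\ge0$ are arbitrary, and the $g_n$ are independent with density $\gamma_2$. Then, with constants depending only on $\sigma_2$:
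\begin{itemize}
\item[(i)] $\E|\det M_{I\setminus E}/\det M|^{1/2}\le C$ for every $E\subset\{1,b\}$;
\item[(ii)] if $\rho=0$, then $\E|M^{-1}(n,1)|^{1/2}\le Ce^{-cn}$ and $\E|M^{-1}(n,b)|^{1/2}\le Ce^{-c(b-n)}$.
\end{itemize}
\end{lem}

\begin{proof}
The ratio $\det M/\det M_{I\setminus\{1\}}$ has the form $w-g_1$, with $w$ independent of $g_1$, and $\sup_{w\in\mathbb C}\E|w-g_1|^{-1/2}<\infty$. The same holds at the other endpoint. Integrating over $g_1$ and then over $g_b$ proves (i).

For (ii) we use the method of \cite{KunzSouillard}. By symmetry it suffices to prove the first bound. Put $r_b=M_{bb}$ and $r_j=M_{jj}-1/r_{j+1}$, so that $M^{-1}(n,1)=(r_1\cdots r_n)^{-1}$. Condition on $g_{n+1},\dots,g_b$. For $j\le n$ let $h_j$ be the density of $r_j$ under the measure weighted by $|r_{j+1}\cdots r_n|^{-1}$. Then $h_n$ is a translate of $\gamma_2$, and
\[
h_{j}=\mathcal G\,\mathcal T_{j}\,\mathcal G\,\mathcal I\,h_{j+1}.
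\]
Here $\mathcal G$ is convolution with the centered normal density of variance $\sigma_2^2/2$, the operator $\mathcal T_j$ is translation by $u_j$, and $\mathcal Ih(r)=|r|^{-1}h(-1/r)$ is unitary on $L^2(\R)$.

We claim that $\|\mathcal G\mathcal I\mathcal G\|<1$. Otherwise there is a sequence of unit vectors $e_k$ such that the Fourier transforms of both $e_k$ and $\mathcal Ie_k$ concentrate at the origin. Both sequences are then $L^2$-close to functions that tend to zero uniformly, so both tend to zero in $L^2([-1,1])$. This is impossible, because $\mathcal I$ exchanges $L^2([-1,1])$ with its orthogonal complement.

It follows that $\|h_1\|_{L^2}\le Ce^{-cn}$. Let $\vartheta(r)=\min(|r|^{3/4},1)$. The function $\vartheta(r)/|r|$ is square integrable, and $r_1$ has a bounded density. The Cauchy--Schwarz inequality therefore gives
\[
\Big(\E|r_1\cdots r_n|^{-1/2}\Big)^2\le\E\frac1{\vartheta(r_1)}\cdot\int h_1(r)\frac{\vartheta(r)}{|r|}\,dr\le Ce^{-cn}.\qedhere
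\]
\end{proof}

\noindent
{\bf Remark:} Part (ii) with $n=b=N$ gives $\E|\partial q_N/\partial q_0|^{-1/2}\le Ce^{-cN}$. Nearby trajectories thus separate exponentially, and the Ehrenfest time of \eqref{eq:map} is logarithmic.

\subsection{The breakdown rate}
\label{sec:rate}

By \eqref{eq:chain}, the pairs $(q_{n-1},q_n)$ modulo $2\pi$ form a Markov chain on the two-torus. It preserves Lebesgue measure, and its two-step transition density is bounded below. By Doeblin's theorem it converges to equilibrium in total variation, uniformly in the starting point. In this subsection $(q_n \bmod 2\pi,f_n,g_n,\zeta_n)_{n\in\mathbb Z}$ denotes the stationary version of the process.

For $\ell\ge1$ let $\varphi=\varphi^{(\ell)}$ be the almost surely unique solution of
\begin{equation}
\label{eq:Jacobi}
\varphi_{n+1}+\varphi_{n-1}=\big(2-U''(q_n)-g_n\big)\varphi_n\quad(0<|n|\le\ell),\qquad\varphi_0=1,\qquad\varphi_n=0\quad(|n|>\ell).
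\end{equation}
We associate with it the quantities
\begin{equation}
\label{eq:local}
g_*=2-\varphi_1-\varphi_{-1}-U''(q_0),\quad\ \Theta=\sum_n\varphi_n^3(t_n+\varsigma\zeta_n),\quad\ \bar\Theta=\sum_n\varphi_n^3t_n,\quad\ \Sigma_p=\sum_n|\varphi_n|^p,
\end{equation}
and we set $\Xi^{(\ell)}=(g_*,\Theta,\bar\Theta,\Sigma_3,\Sigma_6)$. None of these involves $g_0$.

Let $G_\ell$ be the inverse of the Jacobi matrix of \eqref{eq:Jacobi} on $\{1,\dots,\ell\}$. For $1\le n\le\ell$ we have $\varphi_n^{(\ell)}=G_\ell(n,1)$ and $\varphi^{(\ell+1)}_n-\varphi^{(\ell)}_n=G_\ell(n,\ell)\varphi^{(\ell+1)}_{\ell+1}$, and there are similar formulas for negative $n$. Lemma~\ref{lem:Green} yields
\[
\E|\varphi^{(\ell)}_n|^{1/2}\le Ce^{-c|n|},\qquad \E\sum_n|\varphi_n^{(\ell+1)}-\varphi_n^{(\ell)}|^{1/4}\le Ce^{-c\ell}.
\]
By the Borel--Cantelli lemma, $\varphi^{(\ell)}$ almost surely converges at an exponential rate to an exponentially decaying sequence $\varphi$. Consequently $\Xi^{(\ell)}$ converges to the vector $\Xi$ given by \eqref{eq:local} for this limit. In terms of $\Xi$ we define
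\begin{equation}
\label{eq:kappa}
\kappa=\frac{12^{1/3}}{2}\,\Gamma\Big(\frac43\Big)\;\E\bigg[\gamma_2(g_*)\,\frac{|\Theta|^{2/3}}{\Sigma_3}\bigg].
\end{equation}
Since $\Sigma_3\ge\max(1,|\varphi_n|^3)$, we have $|\varphi_n|^3/\Sigma_3\le|\varphi_n|^{1/4}$. Hence $\E\big[|\Theta|/\Sigma_3\big]<\infty$, and $\kappa$ is finite. It is positive because $\Theta\ne0$ almost surely.

\medskip
\noindent
{\bf Remark:} The number $g_*$ is the value of $g_0$ for which $\varphi$ is a null vector of the Hessian, and $-\Theta$ is the third derivative of the action along $\varphi$. So \eqref{eq:kappa} is an average over fold singularities of the action.

\section{Overlap with the exact solution}
\label{sec:overlap}

The mean-square error is determined by the overlap of $\psc$ with $\psi_N$ and by the norm of $\psc$. The overlap is analytic in the diagonal entries of the Hessian. This allows us to move those entries off the real axis, and hence away from the caustics.

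\begin{thm}[{\bf Mean overlap}]
\label{thm:overlap}
For $1\le N\le\hbar^{-1/2}$,
\[
\Big|\,\E\int\psi_N\overline{\psc}\,dx-1\Big|\le CN\hbar^{1/2}.
\]
\end{thm}

\begin{proof}
Since $|\det H|/\overline{\Delta(H)}=\Delta(H)$, the area formula gives
\begin{equation}
\label{eq:overlap}
\E\int\psi_N\overline{\psc}\,dx=\int a(q_0)\,\E\big[\Delta(H)\,e^{-iS(q)/\hbar}\psi_N(q_N)\big]\,dq_0 .
\end{equation}
All integrals converge absolutely, because $\sup|\psi_N|$ has all moments. We will show that the expectation on the right equals $a(q_0)+O(N\hbar^{1/2})$, uniformly in $q_0$.

\emph{Step 1: the moving frame.} Let $\mathcal U=e^{i\hbar\partial^2/2}$. Galilean invariance of $\mathcal U$, applied at each step, shows that
\[
e^{-iS(q)/\hbar}\psi_N(q_N)=\mathcal J(b_0,\dots,b_{N-1}):=\big(\mathcal Ub_{N-1}\cdots\mathcal Ub_0\,a(q_0+\cdot)\big)(0),
\]
where $b_n(z)=\exp\big(-\frac i\hbar[V_n(q_n+z)-V_n(q_n)-V_n'(q_n)z]\big)$ acts by multiplication. Conditionally on all the $f_n$ and $g_n$, the matrix $H$ is fixed and the $b_n$ are independent. As $\mathcal J$ is multilinear, we may replace each $b_n$ by its conditional mean
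\[
\bar b_n(z)=\exp\Big(-\frac i\hbar\big[U(q_n+z)-U(q_n)-U'(q_n)z+f_nA_1(z)+g_nA_2(z)\big]-\frac{s(z)}{2\hbar^2}\Big).
\]
Here Gaussian regression gives
\begin{gather*}
A_1(z)=\sigma_1^{-2}\int\omega(\sin\omega z-\omega z)\,\Phi\,d\omega=O(z^3),\\
A_2(z)=\sigma_2^{-2}\int\omega^2(1-\cos\omega z)\,\Phi\,d\omega=\tfrac12z^2+O(z^4),
\end{gather*}
and $s(z)=O(z^6)$ is the variance of $\xi(z)-\xi(0)$ given $\xi'(0)$ and $\xi''(0)$. The derivatives $A_1'$, $A_2'$, $s'$ are bounded.

\emph{Step 2: a cutoff.} Choose $\delta>0$ such that $A_2(z)\ge z^2/4$ for $|z|\le2\delta$. Let $\chi$ be a smooth function that equals $1$ on $[-\delta,\delta]$ and is supported in $[-2\delta,2\delta]$. The operator $\mathcal U$ is unitary on the Sobolev space $W^{1,2}(\R)$, on which evaluation at $0$ is bounded. Therefore $|\mathcal J|\le C^N\prod_n\|b_n\|_{W^{1,\infty}}$ for arbitrary multipliers $b_n$.

The $W^{1,\infty}$ norms of $\bar b_n$ and $\chi\bar b_n$ are at most $C\hbar^{-2}(1+|f_n|+|g_n|)$. For $(1-\chi)\bar b_n$ this bound holds with an extra factor $e^{-c/\hbar^2}$, because $s(z)\ge c$ for $|z|\ge\delta$. Also $|\det H|\le\prod_n(C+|g_n|)$. Replacing the $\bar b_n$ by $\chi\bar b_n$ one at a time thus changes the expectation by at most $N(C\hbar^{-2})^Ne^{-c/\hbar^2}\le\hbar$.

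\emph{Step 3: expansion about the quadratic action.} Put $B_n=\chi\bar b_n$ and $B_n^0(z)=e^{-iV_n''(q_n)z^2/2\hbar}$. For $n=0$, multiply these functions by $a(q_0+z)$ and $a(q_0)$, respectively. By dominated convergence, the expectation left after Step 2 is the limit as $\rho\downarrow0$ of
\[
\E\bigg[\frac{\Delta(H+i\rho)}{(2\pi i\hbar)^{N/2}}\int_{\R^N}e^{i\langle z,(L+i\rho)z\rangle/2\hbar}\prod_{n}B_n(z_n)\,dz\bigg].
\]
Write $B_n=B_n^0+(B_n-B_n^0)$ and expand the product. Let $E_J$ be the term in which the differences occupy the set $J\subset\{0,\dots,N-1\}$. By \eqref{eq:Fresnel}, $E_\emptyset=a(q_0)$. For $J\ne\emptyset$ we carry out the Gaussian integration over the variables outside $J$. Up to a factor $a(q_0)$ when $0\notin J$, we obtain
\begin{equation}
\label{eq:EJ}
E_J=\E\bigg[\frac{\Delta(H+i\rho)}{\Delta\big((H+i\rho)_{J^c}\big)}\int_{\R^J}e^{i\langle z,X z\rangle/2\hbar}\prod_{j\in J}\frac{(B_j-B_j^0)(z_j)\,dz_j}{(2\pi i\hbar)^{1/2}}\bigg].
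\end{equation}
Here $X$ is the Schur complement on $J$ of the matrix $L+i\rho-\diag\big(V_n''(q_n)\mathbf 1_{n\notin J}\big)$. It has positive imaginary part and does not depend on the $g_j$ with $j\in J$.

\emph{Step 4: a complex shift.} For $j\in J$, the expression inside the expectation \eqref{eq:EJ} is holomorphic in $g_j$ on the strip $-1\le\Imag g_j\le0$, with polynomial growth. We replace $g_j$ by $g_j-i$ in the Gaussian average. The cost is a factor $C^{|J|}$, since $|\gamma_2(g-i)|=C\gamma_2(g)$. After the shift, both $B_j$ and $B_j^0$ are $O(e^{-z^2/4\hbar})$. Taylor's formula and the inequality $1-e^{-s/2\hbar^2}\le\sqrt s/\hbar$ give, for all real $z$,
\[
|B_j-B_j^0|(z)\le C(1+|f_j|+|g_j|)\Big(|z|+\frac{|z|^3}{\hbar}\Big)e^{-z^2/4\hbar}.
\]
The term $|z|$ accounts for $\chi$ and $a$. Setting $\widetilde H=H+i\rho+i\diag(\mathbf 1_J)$, we conclude that
\[
|E_J|\le(C\hbar^{1/2})^{|J|}\;\E\bigg[\Big|\frac{\det\widetilde H}{\det\widetilde H_{J^c}}\Big|^{1/2}\prod_{j\in J}(1+|f_j|+|g_j|)\bigg].
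\]

In the permutation expansion of the tridiagonal determinant $\det\widetilde H$, each $j\in J$ is either fixed or exchanged with one of its neighbors. Group the terms according to these choices. The ratio of determinants becomes a sum of at most $3^{|J|}$ products. Each product consists of some of the entries $\widetilde H_{jj}$, $j\in J$, and of one ratio as in Lemma~\ref{lem:Green}(i) for each of the at most $|J|+1$ intervals that make up $J^c$. Given the trajectory and $(g_j)_{j\in J}$, these ratios are independent. Hence $|E_J|\le(C\hbar^{1/2})^{|J|}$, uniformly in $\rho$, and
\[
\sum_{J\neq\emptyset}|E_J|\le(1+C\hbar^{1/2})^N-1\le C'N\hbar^{1/2}.
\]
Since $\int a^2=1$, the theorem follows from \eqref{eq:overlap}.
\end{proof}

\section{Mean-square norm of the semiclassical wave function}
\label{sec:norm}

In this section we put $\eps=\hbar^{1/3}$, fix $\tau_0>0$, and assume $1\le N\le\tau_0/\eps$. Constants may now depend on $\tau_0$. By \eqref{eq:VV}, $\|\psc\|^2$ is the integral of a sum over pairs of trajectories with a common endpoint. The diagonal pairs contribute $\int a^2=1$, by the area formula. It remains to evaluate the contribution of distinct pairs.

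\subsection{Pairs of trajectories}

We use the Kac--Rice formula in the following form (see \cite{AzaisWschebor}, Theorems~6.2 and~6.4, Propositions~6.5 and~6.11). Let $X$ be a smooth Gaussian field on an open set $O\subset\R^d$, with values in $\R^{d'}$, such that $X(x)$ has a density $p_x$ for every $x$. If $d<d'$, then $X$ almost surely has no zeros. If $d=d'$, then
\[
\E\sum_{X(x)=0}\Psi\big(x,Y(x)\big)=\int_O p_x(0)\,\E\Big[|\det DX(x)|\,\Psi\big(x,Y(x)\big)\,\Big|\,X(x)=0\Big]dx
\]
for every continuous finite-dimensional field $Y$ that is jointly Gaussian with $X$, and every Borel function $\Psi\ge0$. (Both sides define measures, so the Borel case follows from the continuous one.)

For two sequences $q,q'$ with $q_N=q_N'$ let $m=(q+q')/2$ and $z=q-q'$. Thus $z_N=0$, and we regard $z$ as a vector in $\R^N$.

For a fixed endpoint, two distinct trajectories almost surely satisfy $z_n\ne0$ for all $n<N$. Indeed, suppose that $E=\{n<N:z_n=0\}$ is a nonempty proper subset of $\{0,\dots,N-1\}$, and choose $n\in E$ adjacent to a point of its complement. The equations of motion give $(Lz)_n=0$, which is a nontrivial linear condition. The pairs subject to these constraints form an open subset of a space of dimension $2N-|E|-1$. On that set a nondegenerate Gaussian field with $2N-|E|$ components has to vanish, which almost surely does not happen.

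Assume from now on that $z_n\neq0$ for $n<N$. In the following formulas the integrals are over $|u|\le1/2$, and the derivatives of $V_n$ under them are evaluated at $m_n+uz_n$:
\begin{gather*}
F_n=\tfrac12\big(V_n'(q_n)+V_n'(q_n')\big),\qquad Y_n=\int V_n''\,du,\qquad \widetilde T_n=\int V_n'''\,du,\\
T_n=\int\big(\tfrac32-6u^2\big)V_n'''\,du,\qquad Q_n=\frac1{12}\int\big(\tfrac32-6u^2\big)V_n''''\,du.
\end{gather*}
The variables $F_n,T_n,\widetilde T_n$ depend on the odd part of $\xi_n$ about $m_n$, and $Y_n,Q_n$ depend on the even part. Both $q$ and $q'$ are trajectories if and only if
\begin{equation}
\label{eq:pair}
F_n=2m_n-m_{n-1}-m_{n+1},\qquad Y_n=v_n:=(Lz)_n/z_n\qquad(0\le n<N).
\end{equation}
Define $M=L-\diag(v_n)$. This matrix depends only on $z$, and $Mz=0$. When \eqref{eq:pair} holds, summation by parts gives $S(q)-S(q')=\sum_n[z_nF_n-V_n(q_n)+V_n(q_n')]$. The error formula for the trapezoidal rule then yields
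\begin{equation}
\label{eq:differences}
\begin{gathered}
S(q)-S(q')=\frac1{12}\sum_nz_n^3T_n,\\
H=M-\diag\big(z_n^2Q_n+\tfrac12z_n\widetilde T_n\big),\qquad H'=M-\diag\big(z_n^2Q_n-\tfrac12z_n\widetilde T_n\big),
\end{gathered}
\end{equation}
where $H$ and $H'$ are the Hessians at $q$ and $q'$.

Let $\phi_n$ be the density of $(F_n,Y_n)$ at the values \eqref{eq:pair}. Let $\widehat\PP$ be the law of the potentials conditioned on \eqref{eq:pair}, and $\widehat\E$ the corresponding expectation. The $V_n$ remain independent under $\widehat\PP$. We apply the Kac--Rice formula to $(\nabla S(q),\nabla S(q'))$ and integrate over the endpoint. This gives
\begin{equation}
\label{eq:KacRice}
\E\|\psc\|^2=1+\int a(q_0)a(q_0')\,\widehat\E\Big[\overline{\Delta(H)}\,\Delta(H')\,e^{i(S(q)-S(q'))/\hbar}\Big]\prod_{n=0}^{N-1}\frac{\phi_n}{|z_n|}\;dm\,dz,
\end{equation}
with $m\in\R^{N+1}$ and $z\in\R^N$. The formula is valid provided that the \emph{absolute integral}, in which every factor is replaced by its modulus, is finite.

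Fix a small $\delta\in(0,1)$. Call a pair \emph{close} if $\max_n|z_n|\le\delta$, and \emph{distant} otherwise. The absolute integral is bounded for distant pairs in the next lemma, and for close pairs in the proof of Proposition~\ref{prop:upper}.

\begin{lem}[{\bf Distant pairs}]
\label{lem:far}
The absolute integral over distant pairs is at most $C^N$. Their contribution to \eqref{eq:KacRice} is $O(e^{-c/\hbar^2})$.
\end{lem}

\begin{proof}
Let $P_n=4+|Y_n|+|V_n''(q_n)|+|V_n''(q_n')|$, so that $|\det H\det H'|^{1/2}\le\prod_nP_n$. Solving $Mz=0$ backwards from $z_N=0$ gives $\max_n|z_n|\le|z_{N-1}|\prod_nP_n$. For a distant pair this implies $1\le\delta^{-1}\min(1,|z_{N-1}|)\prod_nP_n$. The absolute integrand is therefore at most
\[
C\,\mathbf 1_K(q_0)\mathbf 1_K(q_0')\,\min(1,|z_{N-1}|)\prod_{n}\frac{\phi_n}{|z_n|}\,\widehat\E P_n^2 .
\]
Integrate the factor with $n=N-1$ over $m_N$. By Gaussian regression on $Y_{N-1}$, the result is at most $C$ divided by the standard deviation of $z_{N-1}Y_{N-1}$. That standard deviation is at least $c\min(1,|z_{N-1}|)$.

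For $n<N-1$, the quantity $\phi_n/|z_n|$ is a probability density in $(q_{n+1},q'_{n+1})$. The $n$-th factor thus integrates over these two variables to $\E P_n^2\le C$. Integrating in decreasing order of $n$ proves the first claim.

For the second claim, condition also on all the $V_n''(q_n)$ and $V_n''(q_n')$. This fixes $H$ and $H'$. The difference $S(q)-S(q')$ is still Gaussian, and its variance is at least $c$, by the uniform nondegeneracy of the $2$-jets at a site with $|z_n|>\delta$. Averaging the phase gives a factor $e^{-c/\hbar^2}$, which absorbs $C^N$.
\end{proof}

\subsection{Averaging over the action difference}

In analogy with \eqref{eq:jets} and \eqref{eq:chain}, we now define functions of $(m,z)$ by
\[
f_n=2m_n-m_{n-1}-m_{n+1}-U'(m_n),\qquad g_n=v_n-U''(m_n),\qquad t_n=U'''(m_n)-\frac{\sigma_2^2}{\sigma_1^2}f_n,
\]
and we put $\lambda_n=\phi_n/\big(\gamma_1(f_n)\gamma_2(g_n)\big)$.

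The variables $F_n$ and $Y_n$ are independent. Their means are $U'(m_n)+O(z_n^2)$ and $U''(m_n)+O(z_n^2)$, and their variances are $\sigma_1^2-\frac14\sigma_2^2z_n^2+O(z_n^4)$ and $\sigma_2^2-\frac1{12}\sigma_3^2z_n^2+O(z_n^4)$. For $\tilde\sigma<\sigma$, the ratio of the densities of $\mathcal N(\mu,\tilde\sigma^2)$ and $\mathcal N(0,\sigma^2)$ is at most $(\sigma/\tilde\sigma)\exp\big(\mu^2/(2\sigma^2-2\tilde\sigma^2)\big)$. If $\delta$ is small enough, then for close pairs
\begin{equation}
\label{eq:lambda}
\lambda_n\le1+Cz_n^2,\qquad|\log\lambda_n|\le Cz_n^2(1+f_n^2+g_n^2).
\end{equation}
In mean square, $F_n$ differs from $V_n'(m_n)$ by $O(z_n^2)$, and $T_n,\widetilde T_n$ differ from $V_n'''(m_n)$ by $O(z_n^2)$. Gaussian regression then shows that under $\widehat\PP$:
\begin{itemize}
\item[(R1)] $T_n$ and $\widetilde T_n$ have means $t_n+O\big(z_n^2(1+|f_n|)\big)$. Their variances and their covariance $c_n$ are equal to $\varsigma^2+O(z_n^2)$, and are at least $\varsigma^2/2$.
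\item[(R2)] $Q_n$ is independent of $(T_n,\widetilde T_n)$, and has mean $O(1+|g_n|)$ and variance $O(1)$.
\end{itemize}

Let $\theta_n=z_n^3/(12\hbar)$. For a function $\Psi$ of $\widetilde T_n$, completing the square and shifting the contour gives
\[
\widehat\E\big[e^{i\theta_nT_n}\Psi(\widetilde T_n)\big]=\widehat\E\big[e^{i\theta_nT_n}\big]\;\widehat\E\,\Psi\big(\widetilde T_n+i\theta_nc_n\big).
\]
This holds if $\Psi$ is continuous and of polynomial growth on the closed half-plane $z_n\Imag\widetilde T_n\ge0$, and holomorphic inside. By \eqref{eq:differences}, on these half-planes $\Imag H'\ge0$ and $\Imag H\le0$. So $\overline{\Delta(\overline H)}\,\Delta(H')$ is such an extension of $\overline{\Delta(H)}\,\Delta(H')$, in each of the variables $\widetilde T_n$. For $-1\le t\le1$ put
\begin{equation}
\label{eq:D}
\eta_n=\frac{c_nz_n^4}{24\hbar}>0,\qquad D_n(t)=\tfrac t2z_n\widetilde T_n-z_n^2Q_n+i\eta_n,\qquad D(t)=\diag\big(D_n(t)\big),
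\end{equation}
and define
\[
\mathcal F=\overline{\Delta\big(M+D(-1)\big)}\;\Delta\big(M+D(1)\big),\qquad w_n=\lambda_n\,\widehat\E\, e^{i\theta_nT_n}.
\]
After shifting all $N$ contours, the contribution of close pairs to \eqref{eq:KacRice} becomes $\int\mathcal F\,d\Lambda$, where $\Lambda$ is the complex measure
\begin{equation}
\label{eq:Lambda}
d\Lambda=a(q_0)a(q_0')\,\mathbf 1_{\mathrm{close}}\prod_{n=0}^{N-1}\frac{w_n\gamma_1(f_n)\gamma_2(g_n)}{|z_n|}\;d\widehat\PP\,dm\,dz .
\end{equation}
Its variation $|\Lambda|$ is $\sigma$-finite. By \eqref{eq:lambda} and (R1), there is $c_0>0$ such that
\[
|w_n|\le(1+Cz_n^2)e^{-2c_0(z_n/\eps)^6}\le e^{C\eps^2-c_0(z_n/\eps)^6}.
\]
Since $N\eps\le\tau_0$, it follows that
\begin{equation}
\label{eq:damping}
\prod_n|w_n|\le C\prod_ne^{-c_0(z_n/\eps)^6}.
\end{equation}

\subsection{Expansion in principal minors}

Since $\det M=0$, we have
\begin{equation}
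\label{eq:minors}
\det\big(M+D(t)\big)=\sum_{J\neq\emptyset}\det M_{J^c}\prod_{j\in J}D_j(t).
\end{equation}
From now on $J$ denotes a nonempty subset of $\{0,\dots,N-1\}$. Put
\[
W_J=|\det M_{J^c}|\prod_{j\in J}|z_j|,\qquad Z_J=\prod_{j\in J}\Big(1+|\widetilde T_j|+|Q_j|+\frac{\eta_j}{|z_j|}\Big).
\]
The term with index $J$ in \eqref{eq:minors} has modulus at most $Z_JW_J$. In particular,
\begin{equation}
\label{eq:Fbound}
|\mathcal F|\le\sum_JZ_JW_J.
\end{equation}
The weight $W_J$ supplies the Jacobian of a change of variables that removes all the singular factors from \eqref{eq:Lambda}. To state this, we define a probability measure $\PP_J$ by choosing the following variables independently:
\begin{itemize}
\item $m_0$ uniformly in $K$, and $f_0,\dots,f_{N-1}$ with density $\gamma_1$;
\item $g_n$ for $n\notin J$, with density $\gamma_2$;
\item $y_j=z_j/\eps$ for $j\in J$, with the density $\varpi(y)$ proportional to $e^{-c_0y^6}$.
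\end{itemize}
These variables determine $m$ and $M_{J^c}$. The remaining components of $z$ are then found from $(Mz)_n=0$, $n\notin J$, and they are almost surely nonzero. Finally, the potentials are drawn from $\widehat\PP$. Note that $g_j$ for $j\in J$ is a function of the chosen variables.

\begin{lem}[{\bf Change of variables}]
\label{lem:change}
For every $J$ we have $W_J\,d\Lambda=\eps^{|J|}\,\mathcal D_J\,d\PP_J$, where
\begin{equation}
\label{eq:density}
\mathcal D_J=|K|\,a(q_0)a(q_0')\,\mathbf 1_{\mathrm{close}}\prod_nw_n\prod_{j\in J}\frac{\gamma_2(g_j)}{\varpi(y_j)},\qquad|\mathcal D_J|\le C^{|J|}\prod_{j\in J}\gamma_2(g_j).
\end{equation}
Moreover,
\begin{equation}
\label{eq:mass}
\int Z_J^2W_J\,d|\Lambda|\le(C\eps)^{|J|}.
\end{equation}
\end{lem}

\begin{proof}
The map $m\mapsto(m_0,f_0,\dots,f_{N-1})$ preserves Lebesgue measure. For fixed $m$ and $z_J$, consider the map $z_{J^c}\mapsto g_{J^c}$. It is a bijection up to null sets, with the inverse described above. Since $\partial g_n/\partial z_k=M_{nk}/z_n$, the modulus of its Jacobian is $|\det M_{J^c}|/\prod_{n\notin J}|z_n|=W_J/\prod_n|z_n|$. This proves the formula for $\mathcal D_J$, and the bound on it follows from \eqref{eq:damping}.

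By (R1) and (R2), $\widehat\E Z_J^2\le\prod_{j\in J}C(1+f_j^2+g_j^2+y_j^6)$ for close pairs. The function $(1+g^2)\gamma_2(g)$ is bounded, and the variables $f_j$, $y_j$ are independent under $\PP_J$. This gives \eqref{eq:mass}.
\end{proof}

\noindent
{\bf Remark:} The bound \eqref{eq:mass} plays the role that the estimates of Wegner \cite{Wegner} and Minami \cite{Minami} play for eigenvalues: each additional degeneracy of the Hessian costs a factor $\eps$.

\begin{prop}[{\bf Upper bound}]
\label{prop:upper}
We have
\[
\E\|\psc\|^2=1+\int\mathcal F\,d\Lambda+O(e^{-c/\hbar^2}),\qquad\big|\,\E\|\psc\|^2-1\big|\le CN\eps .
\]
\end{prop}

\begin{proof}
Apply the expansion \eqref{eq:minors} and the same change of variables before the contour shift, that is, with $\eta_n=0$, with $\lambda_n$ in place of $w_n$, and with each $z_j$ integrated over $[-\delta,\delta]$. This bounds the absolute integral over close pairs by $C^N$. Together with Lemma~\ref{lem:far}, it justifies \eqref{eq:KacRice} and proves the first formula. By \eqref{eq:Fbound} and \eqref{eq:mass},
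\[
\int|\mathcal F|\,d|\Lambda|\le(1+C\eps)^N-1\le C'N\eps.\qedhere
\]
\end{proof}

\subsection{The scaling limit}

\begin{thm}[{\bf Growth of the norm}]
\label{thm:norm}
If $\hbar\to0$ and $N\hbar^{1/3}\to\tau\in[0,\infty)$, then $\E\|\psc\|^2\to e^{\kappa\tau}$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:upper} we may assume $\tau>0$, and we must show that $\int\mathcal F\,d\Lambda\to e^{\kappa\tau}-1$. Let $W=\sum_JW_J$. Then
\begin{equation}
\label{eq:partition}
\int\mathcal F\,d\Lambda=\sum_J\int\frac{\mathcal F}{W}\,W_J\,d\Lambda=\sum_J\eps^{|J|}\int\frac{\mathcal F}W\,\mathcal D_J\,d\PP_J .
\end{equation}
Let $\Pi$ be the measure on pairs consisting of a set $J$ and a configuration $(m,z,V)$, whose component with index $J$ is $W_J\,d|\Lambda|$. By \eqref{eq:mass}, its total mass and $\int Z_J^2\,d\Pi$ are bounded. By \eqref{eq:Fbound} and the Cauchy--Schwarz inequality,
\begin{equation}
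\label{eq:UI}
\int\Big|\frac{\mathcal F}W\Big|^2d\Pi=\int\frac{|\mathcal F|^2}{W}\,d|\Lambda|\le\sum_J\int Z_J^2W_J\,d|\Lambda|\le C .
\end{equation}

Call $J$ \emph{regular} if its points are at distance at least $\sqrt N$ from each other and from $0$ and $N$. For fixed $k$ there are $(1+o(1))N^k/k!$ regular sets of size $k$, and $o(N^k)$ other sets of that size. The sets of size $k$ have total $\Pi$-measure at most $C^k/k!$.

We say that a property holds \emph{typically} if it fails on a set of $\Pi$-measure tending to zero. By the preceding counts and \eqref{eq:density}, it is enough to check that, for each fixed $k$, the $\PP_J$-probability of failure tends to zero uniformly over regular $J$ of size $k$. In Steps 1--4, $J$ is regular, $k=|J|$, and the symbols $o(\cdot)$ and $O(\cdot)$ refer to convergence and boundedness in $\Pi$-measure. Let $\ell=\lfloor N^{1/4}\rfloor$ and $I_j=\{j-\ell,\dots,j+\ell\}$.

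\emph{Step 1: localization of $z$.} Under $\PP_J$ the sequence $m$ obeys \eqref{eq:chain}. Given $m$, Lemma~\ref{lem:Green} applies to $M$ on every interval disjoint from $J$. If $l<r$ are consecutive points of $J$ and $G$ is the inverse of $M_{(l,r)}$, then
\[
z_n=G(n,l+1)z_l+G(n,r-1)z_r\quad(l<n<r),\qquad G(l+1,r-1)=1/\det M_{(l,r)}.
\]
On the first and last intervals of $J^c$ the formula for $z_n$ holds with only one term. By Lemma~\ref{lem:Green}(ii), Markov's inequality and a union bound, there is $c_1>0$ such that typically
\begin{equation}
\label{eq:event}
|z_j|\ge\eps^2\ \text{ for } j\in J,\qquad|z_n|\le e^{-c_1\ell}\ \text{ for } n\notin\bigcup_{j\in J}I_j,
\end{equation}
and
\begin{equation}
\label{eq:gap}
|\det M_{(l,r)}|\ge e^{c_1\sqrt N}\quad\text{for consecutive } l,r\in J.
\end{equation}

Let $\zeta_n$ be the variable $\widetilde T_n$ standardized under $\widehat\PP$. The $\zeta_n$ are independent standard Gaussians, independent of $(m,z)$. For $j\in J$ define $\varphi^j=(\varphi^j_n)_{n\in I_j}$ and $\Xi_j=(g_{*j},\Theta_j,\bar\Theta_j,\Sigma_{3,j},\Sigma_{6,j})$ as in \eqref{eq:Jacobi} and \eqref{eq:local}, using the data $(m_n,f_n,g_n,\zeta_n)_{n\in I_j}$ and taking $j$ as the origin. The distances of the windows $I_j$ from each other and from $0$ tend to infinity. By Section~\ref{sec:rate}, therefore, the following holds.
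\begin{itemize}
\item[(L)] Under $\PP_J$, the vector $\big(m_0,(y_j,\Xi_j)_{j\in J}\big)$ converges in law, uniformly over regular $J$ of size $k$. In the limit, $m_0$, the $y_j$ and the $\Xi_j$ are independent, and each $\Xi_j$ has the law of $\Xi$.
\end{itemize}
On each half of $I_j$, the sequence $z_n-z_j\varphi^j_n$ solves the recursion in \eqref{eq:Jacobi}, with boundary values $0$ at $j$ and $z_{j\pm(\ell+1)}$ at the outer end. Lemma~\ref{lem:Green}(ii) and \eqref{eq:event} give
\[
z_n/z_j=\varphi_n^j+O(e^{-c\ell}),\qquad\text{uniformly in } n\in I_j.
\]
In particular, $\max_n|z_n|=O(\eps)$, the pair is typically close, and $g_j=g_{*j}+o(1)$. The maxima over $n$ of $|f_n|$, $|g_n|$, $|\zeta_n|$ and $|Q_n|$ are $O(\log N)$. Using \eqref{eq:lambda}, (R1), \eqref{eq:D} and $\hbar=\eps^3$, we obtain
\begin{equation}
\label{eq:wlimit}
\prod_nw_n=\prod_{j\in J}\exp\Big(\frac{iy_j^3\bar\Theta_j}{12}-\frac{\varsigma^2y_j^6\Sigma_{6,j}}{288}\Big)+o(1)
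\end{equation}
and, uniformly in $t\in[-1,1]$,
\begin{equation}
\label{eq:Dlimit}
\sum_{n\in I_j}\Big(\frac{z_n}{z_j}\Big)^2D_n(t)=\eps\big(t\alpha_j+i\beta_j+o(1)\big),\qquad\alpha_j=\frac{y_j\Theta_j}2,\quad\beta_j=\frac{\varsigma^2y_j^4\Sigma_{6,j}}{24}.
\end{equation}

\emph{Step 2: the minors that contribute.} For regular $J$, let $\mathcal E_J$ be the set of configurations that satisfy \eqref{eq:event}. For all other sets let $\mathcal E_J=\emptyset$. Put $\mathcal R=\sum_{J'}Z_{J'}W_{J'}\mathbf 1_{\mathcal E_{J'}^c}$. By Step 1 and the Cauchy--Schwarz inequality,
\[
\int\frac{\mathcal R}W\,d\Pi=\int\mathcal R\,d|\Lambda|=\int Z_J\mathbf 1_{\mathcal E_J^c}\,d\Pi\longrightarrow0 .
\]
Thus $\mathcal R=o(W)$.

Call $J'$ a \emph{transversal} of $J$ if it consists of exactly one point $j'$ from each window $I_j$. Suppose that a configuration lies in $\mathcal E_J\cap\mathcal E_{J'}$. Since $\eps^2>e^{-c_1\ell}$, every point of either set is within distance $\ell$ of the other set. Both sets are regular, so $J'$ is a transversal of $J$. Hence, on $\mathcal E_J$, the terms of $W$ and of \eqref{eq:minors} that are not indexed by transversals of $J$ have total modulus at most $\mathcal R=o(W)$.

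\emph{Step 3: factorization.} The determinants of $M$ on intervals satisfy the same three-term recursion as the null vector $z$. Comparing initial values, we find
\[
\det M_{[0,r)}=\frac{z_r}{z_0},\qquad\det M_{(l,N)}=\frac{z_l}{z_{N-1}},\qquad\det M_{(l,r)}=z_lz_r\sum_{n=l}^{r-1}\frac1{z_nz_{n+1}} .
\]
Let $l<r$ be consecutive points of $J$, and let $l'\in I_l$, $r'\in I_r$. The last formula gives
\[
\det M_{(l',r')}=\frac{z_{l'}z_{r'}}{z_lz_r}\det M_{(l,r)}\pm\frac{z_{r'}}{z_l}\,d(l,l')\pm\frac{z_{l'}}{z_r}\,d(r,r').
\]
Here $d(l,l)=0$, and otherwise $d(l,l')$ is the determinant of $M$ on the interval strictly between $l$ and $l'$. Typically all entries of $M$ are at most $N$ in modulus, so the last two terms are at most $N^{C\ell}$. By \eqref{eq:gap} they are negligible. Multiplying over the intervals of $(J')^c$, we get
\[
\frac{\det M_{(J')^c}}{\det M_{J^c}}=\prod_{j\in J}\Big(\frac{z_{j'}}{z_j}\Big)^2+O(e^{-c\sqrt N}),
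\]
uniformly over the $(2\ell+1)^k$ transversals $J'$. We sum over the transversals and use Step 2 and \eqref{eq:Dlimit}. The result is
\begin{align}
W&=\eps^k|\det M_{J^c}|\Big(\prod_{j\in J}|y_j|\Sigma_{3,j}+o(1)\Big),\label{eq:Wlimit}\\
\det\big(M+D(t)\big)&=\eps^k\det M_{J^c}\Big(\prod_{j\in J}(t\alpha_j+i\beta_j)+o(1)\Big),\label{eq:detlimit}
\end{align}
uniformly in $t\in[-1,1]$.

\emph{Step 4: the Maslov phase.} Since $\Sigma_{6,j}\ge1$, we have $1/\beta_j=O(1)$. The product in \eqref{eq:detlimit} is therefore bounded away from zero. The function $\Delta(M+D(t))$ is a continuous square root of the left-hand side, so
\[
\Delta\big(M+D(t)\big)=\Delta_0\,(1+o(1))\prod_{j\in J}(t\alpha_j+i\beta_j)^{1/2},
\]
with principal roots, where $\Delta_0$ does not depend on $t$ and $|\Delta_0|^2=\eps^k|\det M_{J^c}|$. For $\beta>0$ we have $\overline{(-\alpha+i\beta)^{1/2}}\,(\alpha+i\beta)^{1/2}=\beta-i\alpha$. With \eqref{eq:Wlimit}, this yields
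\begin{equation}
\label{eq:ratio}
\frac{\mathcal F}W=\prod_{j\in J}\frac{\beta_j-i\alpha_j}{|y_j|\Sigma_{3,j}}+o(1).
\end{equation}

\emph{Step 5: passage to the limit.} Define
\begin{equation}
\label{eq:kappaprime}
\kappa'=\E\int_\R\frac{\gamma_2(g_*)}{|y|\Sigma_3}\Big(\frac{\varsigma^2y^4\Sigma_6}{24}-\frac{iy\Theta}2\Big)\exp\Big(\frac{iy^3\bar\Theta}{12}-\frac{\varsigma^2y^6\Sigma_6}{288}\Big)dy .
\end{equation}
This expression converges absolutely, because $1\le\Sigma_6\le\Sigma_3^2$ and $\E[|\Theta|/\Sigma_3]<\infty$.

In \eqref{eq:partition}, replace $\mathcal F/W$ by its nearest point in the disc of radius $R$ about the origin. By \eqref{eq:UI}, this changes the sum by $O(1/R)$. For fixed $k$ the integrand is now bounded. By \eqref{eq:density}, \eqref{eq:wlimit} and \eqref{eq:ratio}, it differs by $o(1)$ from an almost everywhere continuous function of the vector in (L). We can therefore let $\hbar\to0$ by bounded convergence. Here $a(q_0)a(q_0')$ becomes $a(m_0)^2$, whose integral is $1$, and $\eps^k$ times the number of regular sets tends to $\tau^k/k!$. We then let $R\to\infty$ by dominated convergence. By the independence in (L), the limiting integral factorizes, and
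\[
\int\mathcal F\,d\Lambda\longrightarrow\sum_{k\ge1}\frac{(\kappa'\tau)^k}{k!}=e^{\kappa'\tau}-1 .
\]

It remains to identify $\kappa'$. Let $\E_\zeta$ denote the average over the variables $\zeta_n$ alone. Under it, $\Theta$ is Gaussian with mean $\bar\Theta$ and variance $\varsigma^2\Sigma_6$. The $\E_\zeta$-average of the product of the last two factors in \eqref{eq:kappaprime} is therefore $-\frac{iy}2\,\E_\zeta\big[\Theta e^{iy^3\Theta/12}\big]$. Combining $y$ and $-y$, we obtain
\[
\kappa'=\E\bigg[\frac{\gamma_2(g_*)}{\Sigma_3}\int_0^\infty\E_\zeta\Big[\Theta\sin\frac{y^3\Theta}{12}\Big]dy\bigg].
\]
The integrals $\int_0^R\Theta\sin(y^3\Theta/12)\,dy$ are bounded by $C|\Theta|^{2/3}$. As $R\to\infty$ they converge to $\frac12\,12^{1/3}\,\Gamma(4/3)\,|\Theta|^{2/3}$. Dominated convergence and \eqref{eq:kappa} give $\kappa'=\kappa$.
\end{proof}

\section{The breakdown time}
\label{sec:breakdown}

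We now combine the results of the last two sections.

\begin{thm}[{\bf The $\hbar^{-1/3}$ law}]
\label{thm:main}
Assume (H1)--(H2), and let $\kappa\in(0,\infty)$ be given by \eqref{eq:kappa}. For every $\tau_0>0$ there is a constant $C$ such that, for all sufficiently small $\hbar$,
\begin{equation}
\label{eq:main1}
\E\|\psi_N-\psc\|^2\le CN\hbar^{1/3}\qquad\text{for }1\le N\le\tau_0\hbar^{-1/3}.
\end{equation}
Moreover,
\begin{equation}
\label{eq:main2}
\lim_{\hbar\to0}\ \max_{1\le N\le\tau_0\hbar^{-1/3}}\Big|\,\E\|\psi_N-\psc\|^2-\big(e^{\kappa N\hbar^{1/3}}-1\big)\Big|=0 .
\end{equation}
Consequently, for every tolerance $\theta>0$, the first time $N_\hbar(\theta)$ at which $\E\|\psi_N-\psc\|^2\ge\theta$ satisfies
\begin{equation}
\label{eq:main3}
N_\hbar(\theta)\sim\frac{\log(1+\theta)}{\kappa}\,\hbar^{-1/3}\qquad\text{as }\hbar\to0.
\end{equation}
\end{thm}

\begin{proof}
Since $\|\psi_N\|=1$, Theorem~\ref{thm:overlap} gives
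\[
\E\|\psi_N-\psc\|^2=\E\|\psc\|^2-1+O(N\hbar^{1/2}).
\]
The bound \eqref{eq:main1} now follows from Proposition~\ref{prop:upper}. If \eqref{eq:main2} failed, it would fail along a sequence on which $N\hbar^{1/3}$ converges, contrary to Theorem~\ref{thm:norm}. Finally, \eqref{eq:main3} follows from \eqref{eq:main2} with any $\tau_0>\kappa^{-1}\log(1+\theta)$.
\end{proof}

\noindent
{\bf Remark:} A normalizing constant does not repair the approximation. For $\lambda\in\mathbb C$ and $N\hbar^{1/3}\to\tau$, Theorems~\ref{thm:overlap} and~\ref{thm:norm} give
\[
\E\|\psi_N-\lambda\psc\|^2\longrightarrow1-2\operatorname{Re}\lambda+|\lambda|^2e^{\kappa\tau}\ \ge\ 1-e^{-\kappa\tau}.
\]
The normalized correlation of the two wave functions tends to $e^{-\kappa\tau/2}$.

\medskip
\noindent
{\bf Remark:} The rate $\kappa$ does not depend on $a$ or $p_0$. For phase screens ($U=0$), the variables $t_n+\varsigma\zeta_n$ are independent centered Gaussians of variance $\sigma_3^2$, and they are independent of $\varphi$. Averaging over them reduces \eqref{eq:kappa} to
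\[
\kappa=\Big(\frac34\Big)^{1/3}\Gamma\Big(\frac53\Big)\,\sigma_3^{2/3}\;\E\bigg[\gamma_2(g_*)\frac{\Sigma_6^{1/3}}{\Sigma_3}\bigg],
\]
where the expectation depends only on $\sigma_2$. In this case the range of ray theory is determined, to leading order, by the fourth and sixth moments of the spectral density.

\section{Summary}
\label{sec:summary}

We have shown that the Van Vleck--Gutzwiller sum for a randomly kicked particle is accurate in mean square for $o(\hbar^{-1/3})$ kicks, and that its error after $\tau\hbar^{-1/3}$ kicks tends to $e^{\kappa\tau}-1$. The error is asymptotically orthogonal, in the mean, to the exact solution. It comes from pairs of trajectories that nearly coincide except during finitely many short episodes, each of which corresponds to a fold of the discrete action. This proves the time scale of \cite{STH} for the systems \eqref{eq:map}, with no loss in the exponent and with its constant.

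Several questions remain open. The main one is the deterministic case $\xi=0$: we use the noise both to localize the null vectors of the Hessian and to decorrelate the actions of distant trajectories. It would also be of interest to treat several degrees of freedom, where the Hessian is a block Jacobi matrix, and continuous time, where \eqref{eq:quantum} is replaced by a Schr\"odinger equation with a potential that is white in time. Finally, our breakdown statement concerns the mean-square error. Whether $\|\psi_N-\psc\|^2$ concentrates around its mean for a single realization of the noise is not decided here.

\begin{thebibliography}{99}

\bibitem{AizenmanMolchanov} M.~Aizenman and S.~Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.} 157 (1993), 245--278.

\bibitem{Anantharaman} N.~Anantharaman. Entropy and the localization of eigenfunctions. \emph{Ann. of Math.} 168 (2008), 435--475.

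\bibitem{AzaisWschebor} J.-M.~Aza\"is and M.~Wschebor. \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.

\bibitem{BermanZaslavsky} G.~P.~Berman and G.~M.~Zaslavsky. Condition of stochasticity in quantum nonlinear systems. \emph{Physica A} 91 (1978), 450--460.

\bibitem{BBTV} M.~V.~Berry, N.~L.~Balazs, M.~Tabor, and A.~Voros. Quantum maps. \emph{Ann. Physics} 122 (1979), 26--63.

\bibitem{BouzouinaRobert} A.~Bouzouina and D.~Robert. Uniform semiclassical estimates for the propagation of quantum observables. \emph{Duke Math. J.} 111 (2002), 223--252.

\bibitem{Brown} M.~G.~Brown, J.~A.~Colosi, S.~Tomsovic, A.~L.~Virovlyansky, M.~A.~Wolfson, and G.~M.~Zaslavsky. Ray dynamics in ocean acoustics. arXiv:nlin/0109027.

\bibitem{CombescureRobert} M.~Combescure and D.~Robert. Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow. \emph{Asymptot. Anal.} 14 (1997), 377--404.

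\bibitem{CFS} F.~Constantinescu, J.~Fr\"ohlich, and T.~Spencer. Analyticity of the density of states and replica method for random Schr\"odinger operators on a lattice. \emph{J. Stat. Phys.} 34 (1984), 571--596.

\bibitem{Gutzwiller} M.~C.~Gutzwiller. Phase-integral approximation in momentum space and the bound states of an atom. \emph{J. Math. Phys.} 8 (1967), 1979--2000.

\bibitem{HagedornJoye} G.~A.~Hagedorn and A.~Joye. Exponentially accurate semiclassical dynamics: propagation, localization, Ehrenfest times, scattering, and more general states. \emph{Ann. Henri Poincar\'e} 1 (2000), 837--883.

\bibitem{Hegewisch} K.~C.~Hegewisch, N.~R.~Cerruti, and S.~Tomsovic. Ocean acoustic wave propagation and ray method correspondence: internal wave fine structure. arXiv:physics/0312150.

\bibitem{IngremeauVogel} M.~Ingremeau and M.~Vogel. Emergence of Gaussian fields in noisy quantum chaotic dynamics. arXiv:2306.11617.

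\bibitem{Kaplan98} L.~Kaplan. Multiplicative semiclassical dynamics and the quantization time. arXiv:chao-dyn/9809006.

\bibitem{Kaplan04} L.~Kaplan. Semiclassical accuracy in phase space for regular and chaotic dynamics. arXiv:nlin/0406054.

\bibitem{KunzSouillard} H.~Kunz and B.~Souillard. Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires. \emph{Comm. Math. Phys.} 78 (1980), 201--246.

\bibitem{Maslov} V.~P.~Maslov and M.~V.~Fedoriuk. \emph{Semi-Classical Approximation in Quantum Mechanics}. Reidel, 1981.

\bibitem{Minami} N.~Minami. Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. \emph{Comm. Math. Phys.} 177 (1996), 709--725.

\bibitem{Nonnenmacher} S.~Nonnenmacher. Quantum ergodicity and semiclassical measures: mathematical results. arXiv:2606.12098.

\bibitem{NonnenmacherZworski} S.~Nonnenmacher and M.~Zworski. Quantum decay rates in chaotic scattering. \emph{Acta Math.} 203 (2009), 149--233.

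\bibitem{Schubert} R.~Schubert. Semiclassical wave propagation for large times. arXiv:0705.0134.

\bibitem{STH} M.~A.~Sep\'ulveda, S.~Tomsovic, and E.~J.~Heller. Semiclassical propagation: how long can it last? \emph{Phys. Rev. Lett.} 69 (1992), 402.

\bibitem{TH91} S.~Tomsovic and E.~J.~Heller. Semiclassical dynamics of chaotic motion: unexpected long-time accuracy. \emph{Phys. Rev. Lett.} 67 (1991), 664.

\bibitem{TH93} S.~Tomsovic and E.~J.~Heller. Long-time semiclassical dynamics of chaos: the stadium billiard. \emph{Phys. Rev. E} 47 (1993), 282.

\bibitem{TH03} S.~Tomsovic and E.~J.~Heller. Comment on ``Ehrenfest times for classically chaotic systems''. \emph{Phys. Rev. E} 68 (2003), 038201.

\bibitem{VanVleck} J.~H.~Van Vleck. The correspondence principle in the statistical interpretation of quantum mechanics. \emph{Proc. Natl. Acad. Sci. USA} 14 (1928), 178--188.

\bibitem{Wegner} F.~Wegner. Bounds on the density of states in disordered systems. \emph{Z. Phys. B} 44 (1981), 9--15.

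\end{thebibliography}

\end{document}
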